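\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ind}{\mathrel{\vcenter{\hbox{\ooalign{\hss$\vert$\hss\cr\lower.7ex\hbox{$\smile$}\cr}}}}}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\acl}{acl}

\begin{document}

\title{The Group Configuration Theorem in NTP$_2$ Rosy Theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thorn-independence was introduced so that the geometric methods of
stability theory and of o-minimality could be developed together. The
central such method is the group configuration theorem, which recovers a
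group from a finite pattern of dependences. Its stable and o-minimal
versions rest on different tools, stationarity in one case and topology in
the other.

We prove the theorem for every rosy theory without the tree property of
the second kind, and more generally for every NTP$_2$ theory with an
independence relation. After naming independent parameters, every group
configuration comes from a transitive action of a hyperdefinable group. No
topology, rank, canonical base or higher amalgamation is assumed. The group
is given by generators and relations, and the main point is that every
consequence of the relations has a derivation of linear length. As an
application, every group definable in an algebraically bounded NTP$_2$
field has a type-definable subgroup of full dimension which is isogenous to
a subgroup of an algebraic group.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

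Onshuus \cite{On} defined \th-independence and the class of rosy theories,
which contains the simple and the o-minimal ones. He was motivated by the
parallel between geometric stability theory and o-minimality, and he showed
that the two subjects share one calculus of independence. The natural test
of such a calculus is whether it can produce algebraic structure.

In stable theories this is done by Hrushovski's group configuration theorem
\cite{Hr86}, \cite[Chapter 5]{Pi}. Peterzil \cite{Pe} proved an o-minimal
version, and Wang \cite{Wa} a version for generically stable types. For
simple theories, Ben-Yaacov, Toma\v{s}i\'c and Wagner \cite{BY,BTW}
obtained an \emph{almost} hyperdefinable group, whose equality need not be
type-definable. De Piro, Kim and Millar \cite{dPKM} obtained a
hyperdefinable group under the extra assumption of 4-amalgamation.

We prove one theorem, Theorem \ref{main}, for all NTP$_2$ theories with an
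independence relation. It applies to \th-independence in any NTP$_2$ rosy
theory and to algebraic independence in any NTP$_2$ geometric structure. In
particular it covers structures in which order and randomness occur
together, such as bounded pseudo real closed fields, ultraproducts of the
$p$-adic fields, and their reducts. The group we obtain is hyperdefinable.
In the stable and o-minimal cases the older theorems give a type-definable
group, and we do not claim this in general.

In section 2 we state the theorem and enlarge a configuration to an
infinite simplex. In section 3 we prove the two results that use NTP$_2$: a
vertex of a diagram of triangles can be moved into non-forking position,
and a form of the independence theorem holds over an edge. In section 4 we
take the edges as generators and the triangles as relations, and we bound
the length of derivations. Section 5 contains the applications.

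Several ideas are borrowed. Adding independent copies to the base goes back
to Hrushovski's proof, and our base model has the coheir property of the
lovely pairs of \cite{BPV}. Theorem \ref{amalgam} adapts Hrushovski's
argument with stable relations and S1 ideals \cite{Hr12}; it is a relative
form of the independence theorem of Ben Yaacov and Chernikov \cite{BYC}.
Gowers and Long \cite{GL} studied the group presented by the triples of a
finite partial Latin square through the area of van Kampen diagrams.

\subsection{Notation and Conventions}

We work in a monster model $\mathcal C$ of a complete, possibly
many-sorted, theory $T$. Sets and tuples are small, and tuples may be
infinite. Algebraic closure is taken in the sorts of $T$; to include
imaginaries, replace $T$ by $T^{eq}$. Forking and dividing always have
Shelah's meaning.

An \emph{independence relation} $\ind$ is a strict independence relation in
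the sense of Adler \cite{Ad}. Thus it is automorphism invariant, symmetric,
monotone and transitive, it satisfies extension, finite character and local
character, and $a\ind_A a$ only if $a\subseteq\acl(A)$. The main examples
are \th-independence in a rosy theory \cite{On,Ad}, non-forking in a simple
theory, and algebraic independence when $\acl$ has the exchange property.
We use three standard consequences of the axioms.
\begin{enumerate}
\item[(I1)] If $a\ind_A b$, then $\acl(Aa)\ind_A\acl(Ab)$.
\item[(I2)] If $(b_\alpha)_{\alpha<\lambda}$ is independent over $A$, and
$\lambda$ is large enough in terms of the length of $a$, then $a\ind_A
b_\alpha$ for some $\alpha$.
\item[(I3)] If $\tp(a/Ab)$ does not divide over $A$, then $a\ind_A b$.
\end{enumerate}
Here (I2) follows from local character, and (I3) follows from (I2) applied
to a long independent indiscernible sequence in $\tp(b/A)$.

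A formula $\delta(y,z)$ has TP$_2$ if there are $k<\omega$ and an array
$(c_{st})_{s,t<\omega}$ such that each row $\{\delta(y,c_{st})\}_t$ is
$k$-inconsistent, while $\{\delta(y,c_{s\eta(s)})\}_s$ is consistent for
every $\eta\in\omega^\omega$. A theory is NTP$_2$ if no formula has TP$_2$.
Simple theories and dependent theories are NTP$_2$.

\begin{fact}\label{ntp}
Let $T$ be NTP$_2$ and let $N$ be a model.
\begin{enumerate}
\item \cite[Theorem 1.1]{CK} A formula which forks over $N$ divides over
$N$.
\item \cite[Section 2]{BYC} Let $(b_\alpha)_\alpha$ be an infinite
$N$-indiscernible sequence, and suppose $\tp(a/Nb_0)$ does not fork over
$N$. Then there is $a'$ such that $a'b_\alpha\equiv_N ab_0$ for all
$\alpha$ and $\tp(a'/N(b_\alpha)_\alpha)$ does not fork over $N$.
\end{enumerate}
\end{fact}

A set is \emph{hyperdefinable} if it is the quotient of a type-definable
set by a type-definable equivalence relation. For a hyperdefinable group or
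action, the graph of the operation must be type-definable on
representatives. Two objects are \emph{interbounded} over $B$ if each has
boundedly many conjugates over $B$ and the other.

From now on $T$ is NTP$_2$ and $\ind$ is an independence relation.

\section{Group Configurations}

\subsection{Definitions}

\begin{definition}\label{config}
The tuples $(a,b,c,x,y,z)$ form a \emph{group configuration} over $A$ if
the following hold.
\begin{enumerate}
\item $a,b,c$ are pairwise independent over $A$, and each is algebraic over
$A$ and the other two.
\item $x$ and $y$ are interalgebraic over $Aa$, $y$ and $z$ over $Ab$, and
$x$ and $z$ over $Ac$.
\item Each of $x,y,z$ is independent from $abc$ over $A$, and $y\ind_A z$.
\item There is a nonempty family $(x_t,y_t,z_t)_{t\in I}$ of realizations
of $\tp(xyz/Aabc)$, independent over $Aabc$, such that
\[
a\subseteq\acl(A\bar x\bar y),\qquad b\subseteq\acl(A\bar y\bar z),\qquad
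c\subseteq\acl(A\bar x\bar z).
\]
Here $\bar x=(x_t)_{t\in I}$, and similarly for $\bar y$ and $\bar z$.
\end{enumerate}
\end{definition}

\begin{remark}
Conditions (1)--(3) hold in the usual diagram with lines $abc$, $axy$,
$byz$, $cxz$, in which non-collinear triples are independent. Condition (4)
is the usual faithfulness condition, stated without canonical bases. It is
automatic if on all four lines each point is algebraic over $A$ and the
other two.
\end{remark}

\begin{theorem}\label{main}
Let $T$ be an NTP$_2$ theory with an independence relation, and let
$(a,b,c,x,y,z)$ be a group configuration over $A$. Then there are a model
$N'\supseteq A$ with $N'\ind_A abcxyz$, a group $G$ and a transitive action
of $G$ on a set $X$, all hyperdefinable over $N'$, with the following
properties.
\begin{enumerate}
\item There are $g,h\in G$ and $p\in X$ such that $a,b,c,x,y,z$ are
interbounded over $N'$ with
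\[
g,\quad h,\quad gh,\quad ghp,\quad hp,\quad p
\]
respectively.
\item For every $g'\in G$ and every set $B$ there are $d\ind_{N'}B$ and
$c'\equiv_A c$ such that $g'$ and $c'$ are interbounded over $N'd$. The
same holds for the elements of $X$, with $z$ in place of $c$.
\end{enumerate}
\end{theorem}

In part (2) we may put a representative of $g'$ in $B$. So this part says,
without mentioning a rank, that $G$ and $X$ are no larger than the
configuration requires.

\subsection{First Results}

Fix a group configuration over $A$. We regard it as a tetrahedron with
vertices $0,1,2,\infty$ and edges $a,b,c,x,y,z$. The first step is to add
infinitely many vertices.

\begin{lemma}\label{simplex}
There are a set $A'\supseteq A$ with $A'\ind_A abcxyz$, and tuples
$E_{ij}=E_{ji}$ for distinct $i,j\in\omega\cup\{\infty\}$, such that:
\begin{enumerate}
\item[(S1)] $E_{jk}\subseteq\acl(A'E_{ij}E_{ik})$ whenever $i,j,k$ are
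distinct and $i\neq\infty$;
\item[(S2)] $E_{ij}\ind_{A'}(E_{kl}:j\notin\{k,l\})$ for distinct
$i,j\in\omega$;
\item[(S3)]
$(E_{01},E_{12},E_{02},E_{0\infty},E_{1\infty},E_{2\infty})=(a,b,c,x,y,z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $(x,y,z)$ is the member of index $t_0$ of the family in
Definition \ref{config}(4). Each of $\bar x,\bar y,\bar z$ is independent
from $abc$ over $A$.

Say that $(s,n)\in\{0,1,2\}\times\omega$ has \emph{kind} $s$ and lies in
\emph{block} $n$. Call two such points adjacent if their kinds differ. We
construct tuples $X_v$, and tuples $d_{uv}=d_{vu}$ for adjacent $u,v$, such
that:
\begin{enumerate}
\item[(a)] if $u,v,w$ have kinds $0,1,2$, then
$X_uX_vX_wd_{uv}d_{vw}d_{uw}\equiv_A\bar x\bar y\bar zabc$;
\item[(b)] $d_{uv}\ind_A(X_t:t\neq v)$ for all adjacent $u,v$.
\end{enumerate}
By (a), $d_{uv}\subseteq\acl(AX_uX_v)$ and $X_v\subseteq\acl(AX_ud_{uv})$.
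Begin by putting $\bar x,\bar y,\bar z,a,b,c$ on the points
$(0,0),(1,1),(2,2)$. Condition (b) holds for these three points. For
instance, $\bar z\subseteq\acl(Ab\bar y)$, and each of $a,c$ is independent
from $b\bar y$.

We add the other points one at a time. To add $v'$, take an old point $v$
of the same kind and let $Y=\acl(A(X_t)_{t\neq v})$. Choose an automorphism
$\sigma$ fixing $Y$ pointwise with $\sigma(X_v)\ind_Y X_v$. Put
$X_{v'}=\sigma(X_v)$ and $d_{uv'}=\sigma(d_{uv})$. Then (a) is preserved.
Each $d_{uv'}$ is independent over $A$ from all the old tuples together,
which is (b) at $v'$.

To check (b) at an old point $t$, choose an old $u$ adjacent to both $t$
and $v'$. Since $X_{v'}\subseteq\acl(AX_ud_{uv'})$, condition (b) at $t$
persists for each $d_{st}$ with $s$ old. If $t$ is adjacent to $v'$, then
$d_{v't}$ is interalgebraic with $d_{ut}$ over $Ad_{uv'}$. Hence $d_{v't}$
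is independent from $(X_r:r\neq t)$ over $Ad_{uv'}$. Since $d_{v't}\ind_A
d_{uv'}$, the same holds over $A$. This completes the construction.

Condition (b) has the following consequence. Start with a set $V$ of points
and list further points one at a time, choosing for each new $v$ one tuple
$d_{uv}$ with $u$ in $V$ or listed earlier. Then the chosen tuples and the
single tuple $(X_t)_{t\in V}$ form an independent family over $A$.

Let $A'$ consist of $A$ and all $d_{uv}$ with $u,v$ in the same block. Let
$E_{mn}$ be any $d_{uv}$ with $u$ in block $m$ and $v$ in block $n$. Let
$E_{n\infty}$ be the entry of index $t_0$ of $X_v$, for any $v$ in block
$n$. Different choices are interalgebraic over $A'$: change one point at a
time and use (a). Choosing the three initial points for blocks $0,1,2$
gives (S3). Choosing points of distinct kinds gives (S1).

For (S2), let $V$ be the complement of block $j=\{v_0,v_1,v_2\}$, and
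choose $d_{uv_0},d_{v_0v_1},d_{v_0v_2}$ with $u$ in block $i$. Finally, let
$V$ contain one point of each block, including the three initial points,
and join every other point to the point of $V$ in its block. The chosen
tuples generate $A'$ over $A$ up to algebraic closure, so
$A'\ind_A abcxyz$.
\end{proof}

Write $\Sigma$ for the union of the $E_{ij}$, and let
$\mu=|T|+|A'|+|\Sigma|+\aleph_0$. Fix $\lambda\geq\mu$ which satisfies (I2)
for countable tuples.

\begin{lemma}\label{rich}
There is a model $N\supseteq A'$ with $N\ind_{A'}\Sigma$ and the following
property. Let $A'\subseteq C\subseteq N$ with $|C|\leq\lambda$, and let
$F\subseteq\acl(C\Sigma)$. If $d$ has length at most $\lambda$ and
$d\ind_C F$, then $\tp(d/CF)$ is realized in $N$.
\end{lemma}

\begin{proof}
Suppose $N_0\ind_{A'}\Sigma$, and let $C\subseteq N_0$, $F$ and $d$ be as
in the statement. By extension there is $d'\equiv_{CF}d$ with
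$d'\ind_C N_0\Sigma$. Then $N_0d'\ind_{A'}\Sigma$. By extension again, some
model containing $N_0d'$ is independent from $\Sigma$ over $A'$. Build a
chain of $\lambda^+$ such models, each meeting all the requirements posed
by the previous one, and take its union.
\end{proof}

Fix such an $N$, and let $e_{ij}=e_{ji}$ enumerate $\acl(NE_{ij})$. By a
\emph{small model} we mean a model $M$ of size at most $\mu$ with
$A'\subseteq M\prec N$. For such an $M$, we write $f_{ij}$ for the subtuple
of $e_{ij}$ which enumerates $\acl(ME_{ij})$. Since $M\ind_{A'}\Sigma$, the
$f_{ij}$ satisfy (S1) and (S2) over $M$. Any finitely many entries of the
$e_{ij}$ belong to the $f_{ij}$ for a suitable small $M$.

Until subsection \ref{end}, the letters $a,b,c,x,y,z$ are free for other
uses.

\section{Diagrams}

\subsection{Moving a vertex}

\begin{definition}
A \emph{diagram} is a finite graph, with multiple edges allowed, whose
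vertices have colors in $\omega\cup\{\infty\}$. Adjacent vertices have
different colors, and an edge between colors $i$ and $j$ is labelled by a
realization of $\tp(e_{ij}/N)$. We use the same letter for an edge and its
label. A vertex is \emph{ordinary} if its color is not $\infty$. A triangle
with colors $i,j,k$ is a \emph{face} if its three labels together realize
$\tp(e_{ij}e_{jk}e_{ik}/N)$.
\end{definition}

The labels of a diagram may depend on each other in any way. The next
theorem lets us put a vertex in general position without losing any face.

\begin{theorem}\label{move}
Let $v$ be an ordinary vertex of a diagram, and let $j\in\omega$ differ
from the colors of $v$ and its neighbors. Then we can add a vertex $w$ of
color $j$, an edge $d$ between $w$ and $v$, and, for each edge $e$ between
$v$ and a vertex $u$, an edge $e'$ between $w$ and $u$, so that:
\begin{enumerate}
\item each $(d,e,e')$ is a face;
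\item if $(e_1,e_2,e_3)$ is a face and $e_1,e_2$ are its edges at $v$, then
$(e_1',e_2',e_3)$ is a face.
\end{enumerate}
Given a set $B$ and an edge $e_0$ from $v$ to an ordinary vertex, we can
also arrange that $\tp(e_0'/NB)$ does not fork over $N$.
\end{theorem}

\begin{proof}
Let $i$ be the color of $v$, and let $l$ be the color of the other end of
$e_0$. (If no $e_0$ is given, take any $l\in\omega\setminus\{i,j\}$.) Let
$q$ be the type of $(e_{jk})_{k\neq j}$ over $(e_{st}:j\notin\{s,t\})$, in
variables $(y_k)_{k\neq j}$.

An \emph{approximation} $m$ assigns an element of $N$ to each variable in
$y_i$, and a coordinate position of $e_{ik}$ to each variable in $y_k$ for
$k\neq i,j$, respecting sorts. Let $m_i$ be the resulting tuple from $N$.
If $e\equiv_N e_{ik}$, let $m(e)$ be the tuple of entries of $e$ in the
chosen positions. We say that $m$ \emph{satisfies} $\phi\in q$ if $\phi$
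holds of $m_i$ and the tuples $m(e_{ik})$.

Given $\phi\in q$, take a small model $M$ such that all variables and
parameters of $\phi$ correspond to entries of the $f_{st}$. Put
$F=(f_{st}:j\notin\{s,t\})$. Call a realization $f'=(f'_k)_k$ of
$\tp((f_{jk})_k/F)$ a \emph{copy}. If $f'_i\subseteq N$, then
$f'_k\subseteq\acl(f'_if_{ik})\subseteq e_{ik}$ by (S1). Therefore:
\begin{equation}\label{copy}
\text{a copy with $f'_i\subseteq N$ is given by an approximation
satisfying $\phi$.}
\end{equation}
Such copies exist, by (S2) and Lemma \ref{rich}.

\begin{claim}
If $\phi\in q$ and $\delta(y_l,c)$ divides over $N$, then some
approximation $m$ satisfies $\phi$ and has $\models\neg\delta(m(e_{il}),c)$.
\end{claim}

\begin{proof}
Suppose not. We will show that $\delta$ has TP$_2$. Choose automorphisms
$\sigma_t$ over $N$, for $t<\omega$, such that the formulas
$\delta(y_l,\sigma_t c)$ are $k_0$-inconsistent for some $k_0$.

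Enlarge $M$ so that it also accounts for the variables $y_l$ occurring in
$\delta$. By (S2) and Lemma \ref{rich}, $\tp(F/f_{jl})$ is realized in a
larger small model. Repeating this $\omega$ times, we may assume that
$\tp(F/f_{jl})$ is finitely satisfiable in $M$.

By induction on $n$ we find a set $C\supseteq M$ of size at most $\mu$,
tuples $c_{st}$ in $C$ for $s<n$ and $t<\omega$, and tuples $b_\eta$ for
$\eta\in\omega^n$. We require that each row $\{\delta(y_l,c_{st})\}_t$ is
$k_0$-inconsistent and that
\[
b_\eta\equiv_M f_{jl},\qquad b_\eta\ind_M C,\qquad
\models\delta(b_\eta,c_{s\eta(s)})\ \text{ for all } s<n.
\]
By compactness this gives TP$_2$. The case $n=0$ is trivial, so suppose we
have such data for $n$.

Take a global extension of $\tp(F/f_{jl})$ which is finitely satisfiable in
$M$. Conjugating the data over $M$, we may assume that $F$ realizes it over
$C$ and all the $b_\eta$. Then $b_\eta\equiv_F f_{jl}$ for all $\eta$, by
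invariance. By (I3) we also get $C\ind_M F$ and $b_\eta\ind_M CF$.
Conjugating the data over $F$, we may assume $C\subseteq N$, by Lemma
\ref{rich}.

Fix $\eta$, and take a copy $f'$ with $f'_l=b_\eta$. By (S1),
$f'_i\subseteq\acl(b_\eta F)$, so $f'_i\ind_F C$. Together with (S2) this
gives $f'_i\ind_M CF$. Let $(f^\alpha)_{\alpha<\lambda}$ be realizations of
$\tp(f'/CF)$ which are independent over $CF$. Then
$(f^\alpha_i)_\alpha\ind_C F$, and the family $(f^\alpha_l)_\alpha$ is
independent over $C$. By Lemma \ref{rich} we may conjugate the sequence
over $CF$ so that every $f^\alpha_i$ lies in $N$. By \eqref{copy} and our
assumption, $\delta(f^\alpha_l,c)$ then holds for all $\alpha$.

For each $t$, the tuples $\sigma_t(f^\alpha_l)$ are independent over $C$,
realize $\tp(b_\eta/C)$, and satisfy $\delta(y_l,\sigma_t c)$. By (I2), one
of them is independent from $(\sigma_s c)_{s<\omega}$ over $C$. Call it
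$b_{\eta^\frown t}$. Adding the row $c_{nt}=\sigma_t c$ to $C$ completes
the induction.
\end{proof}

The formulas which fork over $N$ are closed under disjunction, and they
divide by Fact \ref{ntp}(1). So the claim gives an ultrafilter on the set
of approximations with two properties. Each $\phi\in q$ is satisfied by
almost all $m$, and each formula which forks over $N$ fails of $m(e_{il})$
for almost all $m$.

Let $(d,(e')_e)$ realize the limit of the types of $(m_i,(m(e))_e)$ over
$N$, $B$ and the labels of the diagram. Consider a face $(e_1,e_2,e_3)$ as
in (2). It is the image of some $(e_{ik},e_{ik'},e_{kk'})$ under an
automorphism over $N$, and this automorphism commutes with every $m$. The
limit type of $(m(e_{ik}),m(e_{ik'}),e_{kk'})$ over $N$ is the type of
$(e_{jk},e_{jk'},e_{kk'})$. This proves (2). The same argument proves (1)
and the statement about $e_0'$.
\end{proof}

To \emph{move} $v$ is to replace $v$ by $w$ and each edge $e$ at $v$ by
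$e'$. All other labels are unchanged, and all faces remain faces. Unless we
say otherwise, $w$ receives a color that has not been used.

\subsection{Amalgamation over an edge}

\begin{lemma}\label{chain}
Let $e$ be a tuple containing $N$, and let $(B_n)_{n<\omega}$ be an
$e$-indiscernible sequence of tuples containing $e$. Suppose $\tp(x/B_0)$
does not fork over $N$ and $y\subseteq\acl(xe)$. Then there are $x',y'$
such that $x'y'B_n\equiv xyB_0$ for all $n$, and $\tp(x'/B_0B_1\dots)$ does
not fork over $N$.
\end{lemma}

\begin{proof}
Extend the sequence to a very long one $(B_\alpha)_\alpha$, and take $x'$
from Fact \ref{ntp}(2). For each $\alpha$ choose $y_\alpha$ with
$x'y_\alpha B_\alpha\equiv xyB_0$. All the $y_\alpha$ lie in $\acl(x'e)$,
so infinitely many of them are equal. Take a subsequence of order type
$\omega$ on which they are equal, and map it onto $(B_n)_{n<\omega}$ by an
automorphism over $e$.
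\end{proof}

\begin{definition}
Let $e$ be an edge from an ordinary vertex $u$ to a vertex $v$. An
\emph{ear of color $j\in\omega$} on $e$ is a pair of edges $(f,g)$ which
forms a face with $e$, where $f$ joins $u$ to a vertex of color $j$ and $g$
joins that vertex to $v$.
\end{definition}

By (S1), $g\subseteq\acl(fe)$. Any two ears of the same color on $e$ have
the same Lascar strong type over $e$. To see this, assume $e=e_{ik}$, with
$u$ of color $i$. All ears of color $j$ realize $\tp(e_{ij}e_{jk}/e)$, and
by \eqref{copy} this type is finitely satisfiable in the set $e$. So it has
a global $e$-invariant extension. A Morley sequence of that extension over
two given ears continues each of them to an $e$-indiscernible sequence.

\begin{theorem}\label{amalgam}
Let $t$ and $t'=(f',g')$ be ears of the same color on $e$, and let $B$ be a
tuple containing $e$ and $t$. Suppose that neither $\tp(f'/B)$ nor
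$\tp(x/B)$ forks over $N$, and that $y\subseteq\acl(xe)$. Then there are
$x',y'$ with
\[
x'y'B\equiv xyB\qquad\text{and}\qquad x'y'et'\equiv xyet.
\]
\end{theorem}

\begin{proof}
For $s\equiv_e t$ and $B'\equiv_e B$, let $R(s,B')$ say that there are
$x',y'$ such that $x'y'B'\equiv xyB$, $x'y'es\equiv xyet$, and
$\tp(x'/B's)$ does not fork over $N$. This relation is invariant over $e$,
and $R(t,B)$ holds. We must prove $R(t',B)$. Lemma \ref{chain} gives:
\begin{equation}\label{sone}
\begin{gathered}
\text{if $(s_nB_n)_{n<\omega}$ is $e$-indiscernible and $R(s_0,B_0)$
holds,}\\
\text{then $R(s_m,B_n)$ holds for all $m,n$.}
\end{gathered}
\end{equation}

Choose a global extension $\pi$ of $\tp(f'g'/B)$ whose restriction to the
variables of $f'$ does not fork over $N$. Call $B'\equiv_e B$ \emph{good}
if $R(s,B')$ holds for $s\models\pi|B'$. We must show that $B$ is good.

We first show that goodness depends only on the Lascar strong type over
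$e$. If not, there is an $e$-indiscernible sequence $(B_n)_n$ of conjugates
of $B$ in which exactly one of $B_0,B_1$ is good. Let $s\models\pi|B_0B_1$.
One of the types $\tp(sB_0/e)$ and $\tp(sB_1/e)$ satisfies $R$. Call it
$r^+$, and call the other $r^-$. Lemma \ref{chain}, applied to the two
edges of $s$, gives $s^*$ with $s^*B_{2n}B_{2n+1}\equiv sB_0B_1$ for all
$n$. Thus $r^+$ and $r^-$ alternate along the sequence.

By indiscernibility and compactness, for each $n$ there is then an $s_n$
with $s_nB_n\models r^+$ and $s_nB_m\models r^-$ for all $m\neq n$. By
Ramsey's theorem and compactness there is an $e$-indiscernible sequence of
pairs with the same property. This contradicts \eqref{sone}.

Now suppose $B$ is not good. We build a long sequence $(s_\alpha
B_\alpha)_\alpha$. Let $s_\alpha$ realize $\pi$ over $e$ and all earlier
$B_\beta$. Since $s_\alpha$ and $t$ have the same Lascar strong type over
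$e$, we can choose $B_\alpha$ so that $s_\alpha B_\alpha$ and $tB$ do too.
Then $R(s_\alpha,B_\alpha)$ holds. No $B_\beta$ is good, so
$R(s_\alpha,B_\beta)$ fails for $\beta<\alpha$. By the Erd\H{o}s--Rado
theorem there is an $e$-indiscernible sequence whose increasing pairs have
the type of an increasing pair from this sequence. This contradicts
\eqref{sone} again.
\end{proof}

\section{Construction of the Group}

\subsection{Paths}

\begin{definition}
A \emph{path} $P=e_1\cdots e_n$, with $n\geq1$, is a diagram in the shape
of a directed line, all of whose vertices except possibly the last are
ordinary. We identify paths with the same colors and labels, and write
$|P|=n$. An \emph{expansion} replaces an edge by an ear on it, and a
\emph{contraction} is the reverse operation. Each counts as one
\emph{step}. We write $P\sim Q$ if finitely many steps lead from $P$ to
$Q$.
\end{definition}

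Paths are concatenated when the colors match, and $\sim$ respects
concatenation. An edge $e$ between ordinary vertices, read backwards, is
written $e^{-1}$.

\begin{lemma}\label{basic}
\leavevmode
\begin{enumerate}
\item Whenever $ee^{-1}f$ is a path, $ee^{-1}f\sim f$ in four steps.
\item If $eP\sim eQ$ in $n$ steps, then $P\sim Q$ in $n+8$ steps.
\item Moving an interior vertex of a path changes the path by two steps.
Moving the first vertex of $P$ gives a path one step away from $dP$, where
$d$ is the edge from the new vertex to the old one.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), view $e$ and $f$ as edges leaving one vertex $v$, and apply
Theorem \ref{move} at $v$. Direct $d,e',f'$ away from the new vertex. Then
\[
f\sim d^{-1}f'\sim e\,e'^{-1}f'\sim e\,e^{-1}d^{-1}f'\sim e\,e^{-1}f.
\]
For (2), multiply by $e^{-1}$ and use (1) twice. For (3), expand the edge
entering the old vertex through the new vertex, and then contract the old
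vertex. For the first vertex, contract the first two edges of $dP$.
\end{proof}

By (1) and its mirror image, the classes of paths between ordinary colors
form a groupoid. It acts on the classes of paths ending at $\infty$. The
next lemma shows that the relations do not collapse the generators.

\begin{lemma}\label{alg}
If $P\sim y$ and $y$ is a single edge, then $y\subseteq\acl(P)$.
\end{lemma}

\begin{proof}
Form the diagram consisting of $P$ and all the faces used in a derivation.
Let $w_1,\dots,w_n$ be the vertices created by expansions, in order of
creation. Let $h_s$ be the edge entering $w_s$ when it is created. Move
$w_1,\dots,w_n$ in turn, so that $\tp(h_s/Pyh_1\dots h_{s-1})$ does not
fork over $N$. This does not change $P$ or $y$, and later moves do not
change $h_s$. We still have a derivation of $y$ from $P$.

By (S1) and induction along the derivation,
$y\subseteq\acl(Ph_1\dots h_n)$. By (I3), $y\ind_P h_1\dots h_n$. Hence
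$y\subseteq\acl(P)$.
\end{proof}

\subsection{Cones}

\begin{definition}
A \emph{loop} is a diagram in the shape of a cycle, with at least two edges
and at most one vertex of color $\infty$. It is \emph{degenerate} if it
consists of two edges with the same label. Loops are expanded and
contracted as paths are; the vertex created or removed is always ordinary.

A \emph{cone} over a loop or a path is an extra ordinary vertex, the
\emph{apex}, with one edge to each vertex, such that the triangle over each
edge is a face.

Consider a triangle $(x,e,y)$, where $x$ and $y$ join an ordinary apex to
the beginning and the end of $e$. It is a \emph{fan} if zero or more
expansions turn $e$ into a path which has a cone whose first and last edges
are $x$ and $y$. A \emph{weak cone} is defined like a cone, with fans in
place of faces.
\end{definition}

Edges at $\infty$ are always directed towards $\infty$. For other edges,
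the definition of a fan does not depend on the direction. If $(x,e,y)$ is a
fan, then $xe\sim y$: expand $e$, and contract along the cone. So
$y\subseteq\acl(xe)$ by Lemma \ref{alg}.

\begin{lemma}\label{exchange}
Let $L_1$ and $L_2$ be expansions of a loop $L$ at the same edge $e$, with
new vertices $w_1$ and $w_2$. Let $D$ be a diagram containing $L$ and
$L_2$. If $L_1$ has a cone, then $w_2$ can be moved in $D$ so that $L_2$
has a cone. The same holds for weak cones.
\end{lemma}

\begin{proof}
Form an auxiliary diagram $D_1$ from $L$, $L_1$ and the cone. In the weak
case, include all the faces which witness the fans. Let $e$ go from the
ordinary vertex $u$ to $v$, and let $j$ be a color used in neither diagram.

Move $w_1$ in $D_1$ to color $j$, and let $t$ be the resulting ear on $e$.
Let $B$ consist of $t$ and the labels of $L$. Move $w_2$ in $D$ to color
$j$, so that the resulting ear $t'=(f',g')$ has $\tp(f'/B)$ non-forking
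over $N$. Finally, move the apex in $D_1$ so that its edge $x$ to $u$ has
$\tp(x/B)$ non-forking over $N$. Let $y$ be its edge to $v$.

These moves leave $L$ unchanged and preserve the cone or weak cone over
$L_1$. The triangle $(x,e,y)$ is a fan, so $y\subseteq\acl(xe)$. Take
$x',y'$ from Theorem \ref{amalgam}. An automorphism taking $xyB$ to $x'y'B$
carries along the part of the cone over the edges of $L$ other than $e$. An
automorphism taking $xyet$ to $x'y'et'$ carries along the part over $t$.
The two images meet in $x'$ and $y'$, and together they form a cone or weak
cone over $L_2$.
\end{proof}

\begin{corollary}\label{process}
Let $L_0,\dots,L_n$ be loops such that $L_0$ is degenerate and each is
obtained from the previous one by a step. Let $D$ be a diagram containing
them all, in which each expansion creates a new vertex. Then, by moving
each created vertex once, we can arrange that $L_n$ has a weak cone. If all
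steps are expansions, we can arrange that $L_n$ has a cone.
\end{corollary}

\begin{proof}
Any ear on the edge of $L_0$ gives a cone over $L_0$. We proceed by
induction. Moving a created vertex does not affect the loops preceding its
creation. A contraction preserves weak cones, by the definition of a fan.

For an expansion at $e$, Lemma \ref{exchange} shows that it is enough to
find \emph{some} expansion at $e$ with a cone or weak cone. Let $(x,e,y)$
be the triangle over $e$. If it is a fan which needs at least one
expansion, use the first of these expansions. If it is a face, apply
Theorem \ref{move} at the common vertex of $x$ and $e$. We get faces
$(d,e,e')$, $(d,x,x')$ and $(x',e',y)$. The first is an expansion at $e$,
and the other two extend the cone over it.
\end{proof}

\subsection{The length of derivations}

In this subsection, ``boundedly many'' means at most an absolute constant.

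\begin{lemma}\label{ladder}
Suppose a path $R$ has two cones, with first and last edges $x,y$ and
$x',y'$ respectively. Then $x^{-1}y\sim x'^{-1}y'$ in boundedly many steps,
whatever the length of $R$.
\end{lemma}

\begin{proof}
Let $o,o'$ be the two apexes. Number the vertices of $R$ backwards, so that
$v_n$ is the first and $v_0$ the last. The case $n=1$ takes two steps, so
assume $n\geq2$. All moves below are made in the diagram formed by $R$ and
both cones.

For $1\leq k<n$, let $\Pi_k$ be the pentagon with vertices $v_0,o,v,v',o'$
in this order, where $\{v,v'\}=\{v_k,v_{k+1}\}$ and $v$ has even index. To
obtain $\Pi_1$, start from the degenerate loop on $v_1v_0$. Expand its two
edges through $o$ and $o'$, and then expand $ov_1$ through $v_2$. By
Corollary \ref{process}, $\Pi_1$ has a cone after we move $o$, $o'$ and
$v_2$.

In $\Pi_k$, the neighbors of $v_k$ are $v_{k+1}$ and one of $o,o'$. If
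$k+2\leq n$, the edge between these two neighbors forms a face with $v_k$
and also a face with $v_{k+2}$. So $\Pi_k$ and $\Pi_{k+1}$ are expansions
of one quadrilateral at the same edge. By Lemma \ref{exchange} and
induction, $\Pi_{n-1}$ has a cone after we move $v_3,\dots,v_n$ in turn.

Contract along this cone and apply Lemma \ref{basic}(2). We find that the
two arcs of $\Pi_{n-1}$ from $v_n$ to $v_0$ are equivalent in boundedly
many steps. One more contraction removes $v_{n-1}$. This is the required
statement for the moved diagram. Only the three moves of $o$, $o'$ and
$v_n$ have affected the paths $x^{-1}y$ and $x'^{-1}y'$. By Lemma
\ref{basic}(2) and (3), undoing these moves costs boundedly many steps.
\end{proof}

\begin{lemma}\label{fan}
If $(x,e,y)$ is a fan, then $xe\sim y$ in boundedly many steps.
\end{lemma}

\begin{proof}
Let $R$ be the path, with its cone, which witnesses the fan. The loop
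formed by $R$ and $e$ arises from a degenerate loop by expansions alone.
Apply Corollary \ref{process} in a diagram which also contains the given
cone. The moves preserve that cone and do not change $x,e,y$. We obtain a
second cone over the moved $R$, whose first and last edges $x',y'$ form a
face with $e$. By Lemma \ref{ladder}, $e\sim x'^{-1}y'\sim x^{-1}y$ in
boundedly many steps. Multiply by $x$ and use Lemma \ref{basic}(1).
\end{proof}

\begin{theorem}\label{bound}
There is a constant $K$ such that, whenever $P\sim Q$, at most $K(|P|+|Q|)$
steps lead from $P$ to $Q$. Moreover, every path is equivalent to a path of
length at most three.
\end{theorem}

\begin{proof}
Let $L(P,Q)$ be the loop obtained by identifying the first vertices of $P$
and $Q$, and also their last vertices. Start with the degenerate loop on
the last edge of $P$. Repeated use of Lemma \ref{basic}(1) turns it into
$L(P,P)$, and a derivation of $Q$ from $P$ turns that into $L(P,Q)$. The
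common last vertex is present throughout.

Apply Corollary \ref{process}. The last vertex is not moved, and every
other vertex of $L(P,Q)$ is moved at most once. We get a loop $L(P',Q')$
with a weak cone. By Lemma \ref{basic}(3), $P'\sim dP$ and $Q'\sim dQ$,
with boundedly many steps per edge. Here $d$ joins the new first vertex to
the old one, and it is omitted if that vertex was not moved.

Let $x$ and $y$ be the edges from the apex to the first and last vertices.
By Lemma \ref{fan},
\[
xP'\sim y\sim xQ',
\]
again with boundedly many steps per edge. Cancelling $x$ and $d$ proves the
first statement. Taking $Q=P$, we also get $P\sim d^{-1}x^{-1}y$, which
proves the second.
\end{proof}

\begin{corollary}\label{normal}
\leavevmode
\begin{enumerate}
\item For any two fixed sequences of colors, the set of pairs of paths
$P\sim Q$ with those colors is type-definable over $N$.
\item Let $k\in\{0,\infty\}$ and let $B$ be a set. Every path from color
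$0$ to color $k$ is equivalent to a path $h_1h_2h_3$ with colors $0,1,2,k$
and with $h_1h_2\ind_N B$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), we only need derivations of length at most $K(|P|+|Q|)$. Consider
the vertices of such a derivation which lie on neither $P$ nor $Q$. Move
them first to large new colors, and then to distinct colors in a finite set
fixed in advance and disjoint from the colors of $P$ and $Q$. This leaves
finitely many colored shapes of derivation. For each shape, the existence
of suitable labels is a type-definable condition on $P$ and $Q$.

For (2), use Theorem \ref{bound} and expansions to get a path of length
exactly three. Move its two interior vertices to large new colors. Then
move the first to color $1$, with $\tp(h_1/NB)$ non-forking over $N$. Then
move the second to color $2$, with $\tp(h_2/NBh_1)$ non-forking over $N$.
Now apply (I3).
\end{proof}

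\subsection{Proof of Theorem \ref{main}}\label{end}

Let $G$ be the group of classes of paths from color $0$ to color $0$. Let
$X$ be the set of classes of paths from $0$ to $\infty$. By Corollary
\ref{normal}(2), they are quotients of the type-definable sets of paths
with colors $0,1,2,0$ and $0,1,2,\infty$. By Corollary \ref{normal}(1), the
relations $P\sim Q$ and $PQ\sim R$ are type-definable on these sets. So
$G$, $X$ and the action are hyperdefinable over $N$.

For transitivity, take two paths to $\infty$ whose last edges $z',z''$
start at color $2$. Since $y\ind_A z$, we have
$f_{1\infty}\ind_M f_{2\infty}$ for every small model $M$. By Lemma
\ref{rich}, $\tp(e_{1\infty}/e_{2\infty})$ is finitely satisfiable in $N$.
Let $y'$ realize a global coheir of this type over $z'z''$. Then $y'z'$ and
$y'z''$ both have the type of $e_{1\infty}e_{2\infty}$ over $N$. So there
are edges $b',b''$ with $b'z'\sim y'\sim b''z''$. Hence the classes of the
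two paths lie in the same $G$-orbit.

Choose a model $N'\supseteq N$ with $N'\ind_N\Sigma$ which contains edges
$k_1\equiv_N e_{01}$ and $k_2\equiv_N e_{02}$. By transitivity of
independence, $N'\ind_A abcxyz$. Direct all these edges towards the larger
color, and put
\[
g=[e_{01}k_1^{-1}],\qquad h=[k_1e_{12}k_2^{-1}],\qquad p=[k_2e_{2\infty}].
\]
Then $gh=[e_{02}k_2^{-1}]$, $hp=[k_1e_{1\infty}]$ and $ghp=[e_{0\infty}]$.

An automorphism over $N'$ which fixes $e_{01}$ fixes $g$. One which fixes
$g$ sends $e_{01}$ to an equivalent edge, and this edge lies in
$\acl(e_{01})$ by Lemma \ref{alg}. So $g$ and $e_{01}$ are interbounded
over $N'$. Since $e_{01}$ enumerates $\acl(Na)$, so are $g$ and $a$. The
other five cases are identical. This proves part (1).

For part (2), apply Corollary \ref{normal}(2) with $N'B$ in place of $B$,
and take $d=h_1h_2$. By the same argument, $[h_1h_2h_3]$ is interbounded
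with $h_3$ over $N'd$. Finally, $h_3$ enumerates $\acl(Nc')$ for some
$c'\equiv_N c$ if $k=0$, and $\acl(Nz')$ for some $z'\equiv_N z$ if
$k=\infty$. \qed

\section{Rosy Theories and Geometric Structures}

\subsection{The scope of the theorem}

Recall that a theory is \emph{geometric} if $\acl$ has the exchange
property and the quantifier $\exists^\infty$ is eliminated.

\begin{corollary}
The conclusion of Theorem \ref{main} holds for every group configuration
with respect to
\begin{enumerate}
\item \th-independence, in an NTP$_2$ rosy theory;
\item algebraic independence, in an NTP$_2$ geometric theory.
\end{enumerate}
\end{corollary}

Case (1) includes the two classes which motivated \cite{On}, the simple and
the o-minimal theories, and it requires no finiteness of rank. In a simple
theory one may also apply Theorem \ref{main} directly to non-forking.
Condition (4) of Definition \ref{config} then holds as soon as $a$, $b$ and
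$c$ are bounded over $A$ together with the canonical bases of the Lascar
strong types of $xy$ over $Aa$, of $yz$ over $Ab$ and of $xz$ over $Ac$,
respectively. Indeed, a Morley sequence determines its canonical base.

Case (2) includes bounded pseudo real closed and pseudo $p$-adically closed
fields, which are NTP$_2$ by \cite{Mo}. It also includes ultraproducts of
the fields $\mathbb Q_p$, which are NTP$_2$ by \cite{Ch}, and all reducts
of these structures.

\subsection{Type-definable subgroups}

When $a,b,c$ already lie in a group, the construction gives a stabilizer
theorem which needs no translation-invariant ideal.

\begin{corollary}\label{subgroup}
Let $H$ be a group which is definable or $\bigvee$-definable over $A$. Let
$(a,b,c,x,y,z)$ be a group configuration over $A$ with $a,b,c\in H$ and
$c=ab$. Then there is a model $N\supseteq A$, independent from the
configuration over $A$, such that
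\[
S=\{a'b'c'^{-1}: a'\equiv_N a,\ b'\equiv_N b,\ c'\equiv_N c\}
\]
is a type-definable subgroup of $H$. Each $s\in S$ can be written in this
form with $(a',b')\ind_N s$.
\end{corollary}

\begin{proof}
In the proof of Lemma \ref{simplex}, the tuples $d_{uv}$ now lie in $H$.
Put $\gamma_{uv}=d_{uv}$ if the kind of $u$ is smaller than that of $v$,
and put $\gamma_{vu}=\gamma_{uv}^{-1}$ and $\gamma_{uu}=1$. Then
$\gamma_{uv}\gamma_{vw}=\gamma_{uw}$ for pairwise adjacent $u,v,w$.

Choose a point $r_n$ in each block, using the initial points for $n\leq2$.
For adjacent $u,v$ in blocks $m<n$, the product
$\gamma_{r_mu}\gamma_{uv}\gamma_{vr_n}$ does not depend on $u$ and $v$. It
is interalgebraic with $d_{uv}$ over $A'$, so we may take it as $E_{mn}$.
Then $E_{mn}E_{nk}=E_{mk}$ in $H$ for $m<n<k$. Hence multiplying these
entries of the labels along a path, inverted on edges that decrease the
color, defines a homomorphism $G\to H$. By Corollary \ref{normal}(2), its
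image is $S$ and the last statement holds.
\end{proof}

In a rosy theory, any three independent \th-generic elements $a,b,z$ of a
definable group (see \cite{EKP}) give such a configuration, namely
$(a,b,ab,abz,bz,z)$. In a geometric theory the same is true of three
independent elements of maximal dimension. Hence, in an NTP$_2$ geometric
theory, \emph{every $\bigvee$-definable group of finite dimension has a
type-definable subgroup of the same dimension.}

The last corollary was proved for real closed, $p$-adic and pseudofinite
fields by Hrushovski and Pillay \cite{HP}. Montenegro, Onshuus and Simon
\cite{MOS} proved it in algebraically bounded fields for groups carrying a
suitable translation-invariant S1 ideal. Under NTP$_2$, no hypothesis on
the group is needed.

\begin{corollary}
Let $T$ be an algebraically bounded NTP$_2$ theory of perfect fields,
possibly with extra structure, and let $H$ be a definable group. Then there
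are an algebraic group $H_1$ and a type-definable subgroup $S\leq H\times
H_1(\mathcal C)$ such that $\dim S=\dim H$ and both projections of $S$ have
finite kernel.
\end{corollary}

\begin{proof}
By \cite[Proposition 3.1]{HP} there are a set $A$, an algebraic group $H_1$
over $A$, independent generic elements $a,b$ of $H$ over $A$, and
$a_1,b_1\in H_1(\mathcal C)$, such that $a,b,ab$ are interalgebraic over
$A$ with $a_1,b_1,a_1b_1$ respectively. Take $z\in H$ generic over all of
these. Then
\[
\bigl((a,a_1),\ (b,b_1),\ (ab,a_1b_1),\ abz,\ bz,\ z\bigr)
\]
is a group configuration. Let $S$ be given by Corollary \ref{subgroup}. It
contains a translate of the set of realizations of $\tp((a,a_1)/N)$, so
$\dim S\geq\dim H$.

Suppose $s\in S$ has one trivial coordinate, and write $s=a'b'c'^{-1}$ with
$(a',b')\ind_N s$. One coordinate of $c'=s^{-1}a'b'$ is definable from
$a',b'$ over $N$, and the two coordinates of $c'$ are interalgebraic over
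$N$. So $s\in\acl(Na'b')$, and therefore $s\in N$. Both kernels are thus
type-definable and contained in $N$, hence finite. In particular
$\dim S=\dim H$.
\end{proof}

\end{document}
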